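\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\UDP}{\textsf{UDP}}
\newcommand{\SMP}{\textsf{SMP}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\yes}{\textsc{Yes-Instance}}
\newcommand{\no}{\textsc{No-Instance}}

\title{The Exact Approximation Threshold of $k$-Hypergraph Pricing\\ for Bundles of Polynomial Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
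In the $k$-hypergraph pricing problem, a seller prices $n$ items for consumers who each want at most $k$ of them. The algorithm of Balcan and Blum has approximation ratio $R_k=k^k/(k-1)^{k-1}\approx ek$. Chalermsook, Laekhanukit and Nanongkai proved a hardness of $\min\{k^{1-\epsilon},n^{1/2-\epsilon}\}$. When $k$ is a power of $n$, these bounds differ by a power of $n$. We prove the following for both unit-demand and single-minded consumers, assuming that 3SAT has no randomized $2^{N^{1-\Omega(1)}}$-time algorithm.
\begin{itemize}
\item Throughout the range $2\le k\le n^{1/2-\epsilon}$, no polynomial-time algorithm has ratio $(1-\epsilon)R_k$. Neither the constant nor the exponent $1/2$ can be improved.
\item For $k=n^c$ with $c<1/2$ and $m$ consumers, this ratio cannot be achieved even in time $2^{(\log m)^{(1-c)/c-\epsilon}}$. The exponent $(1-c)/c$ is also optimal.
\end{itemize}
The proof bypasses the independent set problem. It reduces directly from a new PCP, which has nearly-linear length and few accepting configurations, and stays sound when every proof symbol is replaced by a list of polylogarithmic size.
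\end{abstract}

\section{Introduction}

This paper determines how well hypergraph pricing can be approximated when the bundles are large. The standard algorithm offers each item with probability $1/k$, at the price that would be best if that item were sold alone~\cite{BB07}. Chalermsook, Laekhanukit and Nanongkai~\cite{CLN13} showed that its ratio cannot be improved by a factor $k^\epsilon$ until $k$ is about $\sqrt n$, where a different algorithm takes over. We show that in this range it cannot be improved even by a factor $1+\epsilon$.

The main case is that of $k$ polynomial in $n$. The usual route to sharp constants, a long code test on top of Unique Games, is not available there. Every ratio $n^c$ is achievable in quasi-polynomial time~\cite{CLN13}, so one cannot expect NP-hardness. Moreover, to reach $k\approx\sqrt n$, a reduction from a formula of size $N$ may use only about $kN$ items.

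\subsection{Problems}

\paragraph{$k$-Hypergraph Pricing}
There are $n$ items in unlimited supply and $m$ consumers. Each consumer has a budget and a \emph{bundle} of at most $k$ items. The seller chooses nonnegative item prices to maximize the revenue. In the \emph{unit-demand} problem (\UDP), a consumer pays the lowest price in her bundle if it is within her budget. In the \emph{single-minded} problem (\SMP), she pays the sum of the prices in her bundle if it is within her budget. Otherwise she pays nothing.

The ratio of the Balcan--Blum algorithm~\cite{BB07} is
\[
R_k=\frac{k^k}{(k-1)^{k-1}},\qquad e(k-1)<R_k<ek .
\]
Ratios $O(\log nm)$~\cite{GHK05} and $O(\sqrt{n\log n})$~\cite{CLN13} are also achievable in polynomial time. On the hardness side, Briest~\cite{Bri08} obtained $k^{\Omega(1)}$ from an average-case assumption. This was raised to $k^{1/2-\epsilon}$ in~\cite{CLN13a} and to $\min\{k^{1-\epsilon},n^{1/2-\epsilon}\}$ in~\cite{CLN13}. For $k=2$, Lee~\cite{Lee15} showed that $R_2=4$ is optimal under the Unique Games Conjecture, a proof of which was recently announced~\cite{UGT}. For $k=n^{\Omega(1)}$ we know of no improvement on~\cite{CLN13}, and in particular of no $\Omega(k)$ bound.

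\paragraph{Satisfiability}
The result of~\cite{CLN13} was stated under the Exponential Time Hypothesis, which was refuted this year (see~\cite{MIT26}). Its proof needs only the randomized form of the weaker \emph{Satisfiability Hypothesis} (SH) of Stearns and Hunt~\cite{SH90}, which remains open. We make the same assumption; see Hypothesis~\ref{hyp}.

\subsection{Our Results}

\begin{table}[h]
\centering\small
\begin{tabular}{l|c|c|c}
\hline
\textbf{Setting} & \textbf{Upper} & \textbf{Lower in \cite{CLN13}} & \textbf{Lower here}\\
\hline
$k\le n^{1/2-\epsilon}$, polynomial time & $R_k$ \cite{BB07} & $k^{1-\epsilon}$ & $(1-\epsilon)R_k$\\
$k=n^c$, time $2^{(\log m)^{(1-c)/c-\epsilon}}$ & $R_k$ \cite{BB07} & $k^{1-\epsilon}$ & $(1-\epsilon)R_k$\\
\hline
\end{tabular}
\caption{Approximation ratios for \UDP{} and \SMP. Here $0<c<1/2$.}
\end{table}

\begin{theorem}[Exact polynomial-time threshold; proof in Section~\ref{sec:main}]\label{thm:main}
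Assume SH. Let $0<\epsilon<1/2$, and let $k=k(n)$ be a polynomial-time computable function with $2\le k\le n^{1/2-\epsilon}$ for large $n$. Then neither \UDP{} nor \SMP{} on $k$-hypergraphs has a randomized polynomial-time $(1-\epsilon)R_k$-approximation algorithm.
\end{theorem}

Bundles may have fewer than $k$ items, so the theorem gives a hardness of $\min\{(1-\epsilon)R_k,\,n^{1/2-\epsilon}\}$ for every $k$. It fails for $k=n^{1/2+\epsilon}$, because of the $O(\sqrt{n\log n})$-approximation.

\begin{theorem}[Quasi-polynomial time; proof in Section~\ref{sec:main}]\label{thm:quasi}
Assume SH. Let $0<c<1/2$, $0<\epsilon<1$ and $k=\lceil n^c\rceil$. Then neither problem has a $(1-\epsilon)R_k$-approximation algorithm whose running time is $2^{(\log m)^{(1-c)/c-\epsilon}}$ times a polynomial.
\end{theorem}

With $+\epsilon$ in the exponent in place of $-\epsilon$, the approximation scheme of~\cite{CLN13} already has ratio $k^{1-\Omega(1)}$.

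\subsection{Techniques}

Like earlier pricing reductions~\cite{Bri08,KKMS09,CLN13}, ours uses geometrically spaced budgets. From Lee's Generalized Max-Dicut~\cite{Lee15} we take the idea of giving each item many price levels and arranging the items acyclically. Lemma~\ref{lem:window} plays the role that the acyclic digraphs of Alon et al.~\cite{ABGLS07} play in his proof. The new idea in the reduction is to replace the long code by random \emph{forbidden values}. These add no items, but they call for a PCP that is sound against lists.

The PCP is built from known parts, used in a new way. We aggregate equations along curves, as in~\cite{MR10}, and subsample the curves, as in~\cite{GS06}. Free bits are shared among many tables, following~\cite{Has99,ST00}. We decode with proofs of proximity as in~\cite{BGHSV06}, and hide the decoded position with Efremenko's code~\cite{Efr12}. A grid makes the free bits of this step negligible; it is in the spirit of the rate amplification of~\cite{FIKW22}. Finally, we decode direct products from a little advice, as in~\cite{FK00,IKW12}, using the entropy argument of~\cite{RT12,BH13}.

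\subsection{Organization}
Section~\ref{sec:overview} is an informal outline, and Section~\ref{sec:prelim} states the tools. The PCP is constructed in Section~\ref{sec:pcp}. The reduction to pricing is in Section~\ref{sec:pricing}, which uses only the statement of Theorem~\ref{thm:pcp}. Section~\ref{sec:algo} contains the matching upper bound.

\section{Overview of the Hardness Proof}\label{sec:overview}

\subsection{The Main Reduction: PCP $\to$ Pricing}

An item is a random test of the PCP, together with a small random set of forbidden values for each variable that the test reads. The item has one price level for each accepting configuration, or \emph{label}, of its test. Given a correct proof, the seller offers an item if none of its forbidden values is true, and prices it at its true label. Almost all items are then offered.

A consumer is attached to an item $v$ and a label $B$. Her bundle consists of $v$ and $k-1$ random items that forbid a value claimed by $B$. She pays if $v$ is priced at $B$ and none of the other items is offered. When $B$ is true, they are indeed not offered.

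Suppose now that the formula is unsatisfiable and a fraction $\sigma$ of the items is offered. A large set of items can avoid only polylogarithmically many forbidden values of a variable. If the PCP is sound against lists of this size, then each of the other $k-1$ items is offered with probability about $\sigma$. The revenue per item is then about $\sigma(1-\sigma)^{k-1}\le 1/R_k$.

The construction needs about $k$ layers of items, each slightly larger than the proof. With $T$ labels per test, it needs about $2^{kT}$ consumers. To let $k$ approach $N$, the proof must have length $N^{1+o(1)}$ and $T$ must be an arbitrarily small power of $N$. The soundness error must still be well below $1/k$.

\subsection{The First Step: SAT $\to$ PCP}

We start from linear equations, for which a good assignment has a predictable pattern of violations: there are almost none. The low-degree extension of the assignment is restricted to $N^{1+o(1)}$ small surfaces, and each surface gets its own table. An \emph{inner test} compares several surfaces through a common point. It has few free bits, and each of its queries, taken alone, is uniformly distributed and says nothing about that point.

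A variable of the final PCP is a tuple of $(\log\log N)^2$ queries to one table. A short list of values for each tuple can be decoded to a single table, given some sample answers as advice. Since the sample queries hide the common point, the decoded tables cannot be tailored to it, and the soundness of the inner test applies.

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base two and $[t]=\{1,\dots,t\}$. The size of the 3SAT formula is $N$, which we take to be large. Asymptotic notation refers to $N\to\infty$ with all constants fixed, uniformly in $k$. Two distributions are $\zeta$-\emph{close} if their total variation distance is at most $\zeta$. We write \yes{} and \no{} for the satisfiable and unsatisfiable cases.

\begin{hypothesis}[SH, randomized form \cite{SH90,MIT26}]\label{hyp}
For every $\epsilon>0$, no bounded-error randomized algorithm decides 3SAT in time $2^{O(N^{1-\epsilon})}$.
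\end{hypothesis}

\paragraph{Known Results:} We use four theorems as black boxes.

\begin{theorem}[Linear equations \cite{MR10}]\label{thm:lin}
For every constant $\eta_0>0$, a 3SAT formula of size $N$ can be mapped in polynomial time to $N^{1+o(1)}$ linear equations over $\F_2$, each in three variables. In the \yes, some assignment satisfies a $1-\eta_0$ fraction of them. In the \no, no assignment satisfies more than a $0.6$ fraction.
\end{theorem}

\begin{theorem}[Low-degree test \cite{HKSS24}]\label{thm:ldt}
There is a constant $\tau>0$ such that the following holds for every finite field $\F$ and every $\delta>(\Delta/|\F|)^\tau$. Let $F:\F^\nu\to\F$, and assign to each line a univariate polynomial of degree at most $\Delta$. If these agree with $F$ on an average fraction $\alpha$ of the points of a line, then some polynomial of total degree at most $\Delta$ agrees with $F$ on at least an $\alpha-\delta$ fraction of $\F^\nu$.
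\end{theorem}

\begin{theorem}[Linear proofs of proximity {\cite[Sections 3 and 8.4]{BGHSV06}}]\label{thm:pcpp}
Fix $\delta_0>0$. Given a subspace $V\subseteq\F_2^\ell$, one can construct in polynomial time a linear map $\Pi:V\to\F_2^{\mathrm{poly}(\ell)}$ and a nonadaptive verifier that reads $O(1)$ bits of a pair $(x,\pi)$ and checks linear equations on them. It always accepts $(x,\Pi(x))$ for $x\in V$. If $x$ has relative distance more than $\delta_0$ from $V$, it rejects with probability at least $1/2$ for every $\pi$.
\end{theorem}

\begin{theorem}[Smooth codes \cite{Efr12}]\label{thm:ldc}
For every constant $r\ge2$ there is an explicit linear code, over a fixed field of characteristic two, that encodes $\ell$ symbols into $\exp\exp(O((\log\ell)^{1/r}\log\log\ell))$ symbols and has the following decoder. Given an index $i$, it samples $2^r$ positions, each uniformly distributed, together with coefficients. On every codeword, the corresponding linear combination equals the $i$th message symbol.
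\end{theorem}

\paragraph{Conditioning:} The next lemma is a standard entropy argument (cf.~\cite{RT12,BH13}).

\begin{lemma}\label{lem:cond}
Let $(Q_i,B_i)_{i\le\ell+t}$ be an exchangeable sequence of pairs, where $Q_i$ has finite range and $B_i$ is a bit. There is $s<t$ such that the following holds for $Z=(Q_i,B_i)_{\ell<i\le\ell+s}$ and $p(Z,Q)=\Pr[B_1=1\mid Z,\,Q_1=Q]$. If $B_1,\dots,B_\ell$ are redrawn independently with means $p(Z,Q_i)$, then the law of $(Z,Q_1,B_1,\dots,Q_\ell,B_\ell)$ stays $(\ell/\sqrt t)$-close to the original.
\end{lemma}

\begin{proof}
Let $h(s)$ be the entropy of $B_1$ given $Q_1$ and $s$ other pairs. It is nonincreasing and lies in $[0,1]$, so $h(s)-h(s+\ell-1)\le\ell/t$ for some $s<t$. The relative entropy of the original law with respect to the new one is
\[
\sum_{i\le\ell}\bigl(H(B_i\mid Q_i,Z)-H(B_i\mid B_1,\dots,B_{i-1},Q_1,\dots,Q_\ell,Z)\bigr)\le\ell\bigl(h(s)-h(s+\ell-1)\bigr)\le\ell^2/t .
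\]
Now apply Pinsker's inequality.
\end{proof}

\section{Nearly-linear length PCP with few labels and soundness against lists}\label{sec:pcp}

Let $\cA$ be a set of variables over an alphabet $\Sigma$, and let $D=\lceil\log^2N\rceil$. A \emph{test} consists of variables $a_1,\dots,a_D\in\cA$ and $T$ strings in $\Sigma^D$, called its \emph{labels}. Repetitions are allowed. A \emph{list assignment} $\cL$ gives each variable a set of at most $\log^6N$ values. For a fixed $\eta$, it \emph{fools} the test if some label $(b_1,\dots,b_D)$ has $b_i\in\cL(a_i)$ for more than $\eta D$ indices $i$.

\begin{theorem}\label{thm:pcp}
Fix $\gamma,\eta\in(0,1)$. A randomized polynomial-time algorithm maps a 3SAT formula of size $N$ to a polynomial-time sampler of tests such that, with probability $1-o(1)$:
\begin{itemize}
\item (Size) $|\cA|\le N^{1+o(1)}$, $|\Sigma|=N^{o(1)}$ and $T\le N^\gamma$.
\item (Uniformity) Each $a_i$ is uniformly distributed in $\cA$.
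\item (\yes) There is an assignment $\cA\to\Sigma$ whose values on $a_1,\dots,a_D$ form a label with probability $1-o(1)$.
\item (\no) Every list assignment fools a random test with probability at most $N^{-3}$.
\end{itemize}
\end{theorem}

\paragraph{Parameters:} Let $q$ be the absolute constant of Lemma~\ref{lem:decoder}. Put $\rho=\eta/5$ and $C=\lceil40/(\gamma\rho)\rceil$. Choose a constant $\beta>0$, and then an integer $d$, with
\begin{equation}\label{eq:const}
(3\beta)^{\rho/3}\le2^{-(C+2)},\qquad \beta\rho d/600\ge C+3+\log(1/\beta).
\end{equation}
Define the constants $K=(dq)^q$, $f=3dK$, $K'=dK2^d$ and $\eta_0=1/(40d^2KK')$. The parameters that depend on $N$ are
\[
u=\lceil(\log\log N)^2\rceil,\qquad w=u^7,\qquad\delta=2^{-w^2}.
\]

\subsection{Surfaces}

Apply Theorem~\ref{thm:lin}, and let $N_1=N^{1+o(1)}$ bound the number of variables. Put $h=2^{w^3}$, $\nu=\lceil\log N_1/\log h\rceil$ and $\Delta=\nu h$. Let $\F$ be the field of size $h\delta^{-c_1}$. Here $c_1$ is an integer constant so large that $\Delta/|\F|\le\delta^3$ and $(\Delta/|\F|)^\tau<\delta$. Since $|\F|=h^{1+c_1/w}$, we have $|\F|^{\nu+1}=N^{1+o(1)}$.

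Identify the variables with points of a grid of side $h$ in $\F^\nu$. Every assignment then extends to a polynomial of degree at most $\Delta$. Fix an $\F_2$-linear map $\theta:\F\to\F_2$ with $\theta(1)=1$, and distinct elements $t_0,\dots,t_{3w^3}$ of $\F$.

A random \emph{surface} $r$ is drawn as follows. Pick $w^3$ equations uniformly and independently, and let $b_{r,i}$ be their right-hand sides. Let $\Gamma:\F\to\F^\nu$ be the curve of degree at most $3w^3$ that visits the variables of the $i$th equation at $t_{3i-2},t_{3i-1},t_{3i}$, and a uniform point at $t_0$. Pick a uniform nonzero $y\in\F^\nu$ and put $\mu_r(t,s)=\Gamma(t)+sy$. Let $\cR$ consist of $|\F|^{\nu+1}$ independent surfaces.

Let $\cZ$ be the space of polynomials $z(t,s)$ of total degree at most $3w^3\Delta$ and degree at most $\Delta$ in $s$. It contains $P\circ\mu_r$ whenever $\deg P\le\Delta$. Put
\[
e_i(z)=\theta\bigl(z(t_{3i-2},0)+z(t_{3i-1},0)+z(t_{3i},0)\bigr).
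\]
We say that $z$ \emph{violates} equation $i$ of $r$ if $e_i(z)\ne b_{r,i}$. It is \emph{valid} for $r$ if it violates at most a tenth of the equations of $r$.

\begin{lemma}\label{lem:surf}
With probability $1-o(1)$ over $\cR$, the following holds.
\begin{itemize}
\item (\yes) There is $P$ of degree at most $\Delta$ such that, for all but a $\delta$ fraction of $r\in\cR$, the polynomial $P\circ\mu_r$ violates at most a $2\eta_0$ fraction of the equations of $r$.
\item (\no) For every $F:\F^\nu\to\F$, with an empty maximum read as zero,
\[
\E_{r\in\cR}\ \max_{z\text{ valid for }r}\ \Pr_{\xi\in\F^2}[z(\xi)=F(\mu_r(\xi))]\le7\delta .
\]
\end{itemize}
\end{lemma}

\begin{proof}
In the \yes, let $P$ extend the good assignment. A random surface fails with probability $e^{-\Omega(w^3)}=o(\delta)$, and Markov's inequality applies.

In the \no, fix $F$. Call a polynomial of degree at most $\Delta$ \emph{popular} if it agrees with $F$ on at least a $\delta$ fraction of the points. Distinct such polynomials agree on at most a $\delta^3$ fraction, so by inclusion--exclusion at most $2/\delta$ are popular. Call a point \emph{explained} if a popular polynomial agrees with $F$ there.

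Obtain $F'$ by redrawing $F$ uniformly at the explained points. A fixed polynomial agrees with $F'$ on $\delta|\F|^\nu$ explained points with probability at most $2^{-\delta|\F|^\nu}$. There are at most $|\F|^{(\Delta+1)^\nu}<2^{\delta|\F|^\nu}$ polynomials. So we can fix $F'$ whose agreement with every polynomial of degree at most $\Delta$ is at most $2\delta$.

Now draw a random surface. For $t\notin\{t_1,\dots,t_{3w^3}\}$, the line $\mu_r(t,\cdot)$ is uniform, and the excluded $t$ form less than a $\delta$ fraction of $\F$. By Theorem~\ref{thm:ldt}, the best agreement of any $z\in\cZ$ with $F'\circ\mu_r$ has expectation at most $4\delta$. This bounds the agreement with $F$ at unexplained points.

If $P$ is popular, the assignment $\theta\circ P$ satisfies at most a $0.6$ fraction of all equations. So $P\circ\mu_r$ is valid with probability $e^{-\Omega(w^3)}$, and with probability at least $1-\delta$ no popular $P$ has a valid restriction. In that case a valid $z$ differs from all these restrictions. Its agreement with $F$ at explained points is then at most $(2/\delta)\cdot3w^3\Delta/|\F|\le\delta$.

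The expected maximum is thus at most $6\delta$. By Hoeffding's inequality, its average over $\cR$ exceeds $7\delta$ with probability at most $\exp(-2\delta^2|\F|^{\nu+1})$. A union bound over the $|\F|^{|\F|^\nu}$ functions $F$ completes the proof.
\end{proof}

From now on we fix $\cR$ with this property.

\subsection{Reading a Surface with Uniform Queries}

Let $\Phi$ be the set of $\F_2$-linear functionals $z\mapsto\theta(\lambda z(\xi))+\kappa e_i(z)$ on $\cZ$, where $\lambda\in\F$, $\xi\in\F^2$, $\kappa\in\F_2$ and $i\in[w^3]$.

\begin{lemma}\label{lem:decoder}
There are an absolute constant $q$, a set $\cP$ of positions with $\omega(1)\le|\cP|\le\exp((\log N)^{o(1)})$, and tables $X_z:\cP\to\F_2$ for $z\in\cZ$, with the following property. For each $\phi\in\Phi$ one can sample $x_1,\dots,x_q$, each uniform in $\cP$, such that:
\begin{itemize}
\item $\sum_lX_z(x_l)=\phi(z)$ always holds, for every $z\in\cZ$.
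\item Every table $X:\cP\to\F_2$ has a \emph{decoding} $z\in\cZ$, not depending on $\phi$, with $\Pr[\sum_lX(x_l)=\phi(z)]\ge1/8$.
\end{itemize}
\end{lemma}

\begin{proof}
We first ignore uniformity. Let $G$ be a binary linear code for $\cZ$ of constant rate, length $\ell$ and constant relative distance $5\delta_0$. The string $E(z)$ contains $G(z)$. For every $\phi$, it also contains the bit $\phi(z)$ and the proof from Theorem~\ref{thm:pcpp} that $G(z)$, followed by $\ell$ copies of $\phi(z)$, lies in the subspace of all such words. To read $\phi$, run this verifier and add a uniformly random linear combination of its checks to the stored bit for $\phi$. The output is a sum of $O(1)$ distinct coordinates, and on $E(z)$ it equals $\phi(z)$.

Given an arbitrary string, let $G(z)$ be a codeword nearest to its first part. If the stored bit is $\phi(z)$, then the output is $\phi(z)$ with probability at least $1/2$. Otherwise the tested word has distance at least $5\delta_0/4$ from the subspace. Some check then fails with probability at least $1/2$, so the wrong bit is flipped with probability at least $1/4$. In both cases the output is $\phi(z)$ with probability at least $1/4$.

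Next, encode $E(z)$ by Theorem~\ref{thm:ldc} with $r=50$, obtaining a word $(c_y)_y$ over a field $\mathbb K$. The length of $E(z)$ is $|\F|^{O(1)}=2^{O((\log\log N)^{42})}$, so the new length is $\exp((\log N)^{o(1)})$. Fix an $\F_2$-linear $\theta':\mathbb K\to\F_2$ with $\theta'(1)=1$. The positions are the pairs $(y,\alpha)$ with $\alpha\in\mathbb K$, and $X_z(y,\alpha)=\theta'(\alpha c_y)$. A term $\theta'(ac_y)$ is read as $X_z(y,\alpha)+X_z(y,\alpha+a)$ for a uniform $\alpha$. In this way each bit of $E(z)$ is a sum of $2^{51}$ entries at uniform positions. We decode the required bits independently, and pad to a common length $q$ with pairs of equal uniform positions.

For an arbitrary table $X$, form the string of most likely decoded bits, and define $z$ from it as above. The decoding errors relative to this string are independent, and each has probability at most $1/2$. Their sum therefore vanishes with probability at least $1/2$, which gives the bound $1/8$.
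\end{proof}

\paragraph{Stars and Probes:}
To draw a \emph{star}, pick $(r_1,\xi_1)\in\cR\times\F^2$ uniformly and call $a=\mu_{r_1}(\xi_1)$ the \emph{center}. Pick $(r_j,\xi_j)$ for $j=2,\dots,d$ independently and uniformly among the pairs that map to $a$. Each pair is uniform in $\cR\times\F^2$, and the $d$ pairs are independent given $a$. We call $d$ random tables \emph{oblivious} if, given the star, they are independent and the law of the $j$th depends only on $j$ and $r_j$.

A \emph{probe} of the star picks one uniform $\lambda\in\F$. Then, independently for each $j\in[d]$, it picks uniform $i\in[w^3]$ and $\kappa\in\F_2$, sets $b_j=\kappa b_{r_j,i}$, and samples positions $x_{j,1},\dots,x_{j,q}$ for the functional $\theta(\lambda z(\xi_j))+\kappa e_i(z)$. Its \emph{outputs} on tables $X_1,\dots,X_d$ are
\[
o_j=b_j+\sum_lX_j(x_{j,l}).
\]
On the honest tables $X_j=X_{P\circ\mu_{r_j}}$, we have $o_j=\theta(\lambda P(a))$ unless the equation picked for $j$ is violated.

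\begin{lemma}\label{lem:star}
In the \no, let $X_1,\dots,X_d$ be oblivious. Except with probability $O(\delta)$ over the star and the tables, every $U\subseteq[d]$ and $y\in\F_2^U$ satisfy
\begin{equation}\label{eq:spread}
\Pr_{\text{probe}}[o_j=y_j\text{ for all }j\in U]\le2^{-|U|/200}.
\end{equation}
\end{lemma}

\begin{proof}
Let $z_j$ be the decoding of $X_j$ and let $V_j=z_j(\xi_j)$. Call $j$ valid if $z_j$ is valid for $r_j$. Let $F_j(a)$ be a value $v$ maximizing $\Pr[j\text{ is valid and }V_j=v\mid a]$. By Lemma~\ref{lem:surf} applied to $F_j$, this maximum has expectation at most $7\delta$. By independence given $a$, the probability that $j$ is valid and $V_j$ lies in the $\F_2$-span of $V_1,\dots,V_{j-1}$ is at most $2^{j-1}\cdot7\delta$. So, except with probability $7\cdot2^d\delta$, the values $V_j$ of the valid $j$ are linearly independent over $\F_2$. The corresponding bits $\theta(\lambda V_j)$ are then uniform and independent.

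Given $\lambda$, the outputs are independent. If $j$ is invalid, the bit $\kappa(e_i(z_j)+b_{r_j,i})$ takes each value with probability at least $1/20$, so $o_j$ takes each value with probability at least $1/160$. If $j$ is valid, then $o_j=\theta(\lambda V_j)$ with probability at least $1/16$, from the case $\kappa=0$. After averaging over $\lambda$, each invalid $j\in U$ contributes a factor of at most $159/160$, and each valid one at most $31/32$. Both are below $2^{-1/200}$.
\end{proof}

\subsection{The Inner Test}

A probe reads $q$ bits to learn one output, which is too many. We now read many probes at once, through sums.

\paragraph{The Grid:}
Consider the grid $[dq]^q$. It has $K$ cells and $K/d$ axis-parallel lines. Given a star, draw $d$ independent probes for each cell $\iota$. We collect their data in vectors of length $d$, written $x_{j,\iota,l}\in\cP^d$ and $b_{j,\iota},o_{j,\iota}\in\F_2^d$. Tables are applied to vectors coordinatewise. Let $L_l(\iota)$ be the line through $\iota$ in direction $l$. For a line $L$ in direction $l$ and a cell $\iota$, define the \emph{line sum} and the \emph{cross sum}
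\[
\sigma_{j,L}=\sum_{\iota'\in L}X_j(x_{j,\iota',l}),\qquad
s_{j,\iota}=\sum_{l=1}^q\ \sum_{\iota'\in L_l(\iota)\setminus\{\iota\}}X_j(x_{j,\iota',l}).
\]
Then
\begin{equation}\label{eq:cross}
s_{j,\iota}=o_{j,\iota}+b_{j,\iota}+\sum_l\sigma_{j,L_l(\iota)} .
\end{equation}
A cross sum involves $\ell_0=dq(dq-1)$ positions. They come from distinct probes, so given the star they are independent and uniform.

\paragraph{The Queries:}
Let $J$ be a large constant, chosen below, and let $\cQ=\cP^J\times\F_2^J$. The inner test queries tables $Y_j:\cQ\to\F_2$. The honest table is $Y_j(\mathbf x,g)=\langle g,X_j(\mathbf x)\rangle$.

For each pair $(j,\iota)$ independently, place the $\ell_0$ positions of its cross sum in uniformly random distinct coordinates of a tuple $\mathbf x\in\cP^J$, and fill the other coordinates uniformly. Let $A:\F_2^J\to\F_2^d$ be the linear map that adds up the placed coordinates, so that $A\,X_j(\mathbf x)=s_{j,\iota}$. Pick $g\in\F_2^J$ uniformly, and query $Y_j(\mathbf x,g+A^{\top}\psi)$ for all $\psi\in\F_2^d$. There are $K'$ queries in total. Given the star, each is uniform in $\cQ$.

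A vector of answers is \emph{admissible} if, for some $c_{j,\iota}\in\F_2$ and $v_\iota,\tilde\sigma_{j,L}\in\F_2^d$, the answer to every query $(j,\iota,\psi)$ is
\[
c_{j,\iota}+\langle\psi,\tilde s_{j,\iota}\rangle,\qquad\text{where }\ \tilde s_{j,\iota}=v_\iota+b_{j,\iota}+\sum_l\tilde\sigma_{j,L_l(\iota)} .
\]
Each of $c$, $v$ and $\tilde\sigma$ consists of $dK$ bits, so at most $2^f$ vectors are admissible. By~\eqref{eq:cross}, the honest answers are admissible unless one of the $d^2K$ picked equations is violated. The test \emph{passes on} $U\subseteq[d]$ if the answers of the tables $Y_j$ with $j\in U$ extend to an admissible vector.

We choose $J$ by the next claim, with $\zeta=\beta2^{-Cf}/f$.

\begin{claim}\label{clm:local}
For every $\zeta>0$ there is a constant $J$ with the following property. Let $\mathbf x\in\cP^J$ be uniform, let $B\in\F_2^J$ be arbitrarily correlated with it, and let $i_1,\dots,i_{\ell_0}$ be uniformly random distinct coordinates. There is a random table $X:\cP\to\F_2$, independent of all these, such that $(\mathbf x_{i_l},B_{i_l})_{l\le\ell_0}$ is $\zeta$-close to $(\mathbf x_{i_l},X(\mathbf x_{i_l}))_{l\le\ell_0}$.
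\end{claim}

\begin{proof}
Permute the $J$ pairs at random, and apply Lemma~\ref{lem:cond} with $\ell=\ell_0$ and $t=\lceil(3\ell_0/\zeta)^2\rceil$. Among the positions outside $Z$, take $\lfloor(J-t)/\ell_0\rfloor$ disjoint groups of size $\ell_0$, the first group being the first $\ell_0$ positions. The groups are independent of each other and of the positions in $Z$. The rest of $Z$ is fewer than $t$ bits, so the mutual informations of the groups with $Z$ add up to at most $t$. They are equal by symmetry. For large $J$, Pinsker's inequality shows that $Z$ and the first group are $\zeta/3$-close to independent.

Draw a fresh copy $Z'$ of $Z$, and let the bits $X(x)$ be independent with means $p(Z',x)$. The only further error comes from a repeated position in the first group, which has probability $o(1)$.
\end{proof}

\begin{lemma}\label{lem:inner}
In the \no, let $Y_1,\dots,Y_d$ be oblivious. Except with probability $O(\delta)$ over the star and the tables, the inner test passes on any given $U$ with $|U|\ge\rho d$ with probability at most $2^{-Cf}$.
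\end{lemma}

\begin{proof}
Given $Y_j$ and $\mathbf x$, let $y(g)=(-1)^{Y_j(\mathbf x,g)}$, and draw $B\in\F_2^J$ with probability equal to the squared Fourier coefficient $\hat y(B)^2$. Claim~\ref{clm:local} turns this into a random table $X_j$ whose law depends only on $Y_j$. Draw these tables independently; they are oblivious. By Lemma~\ref{lem:star} and Markov's inequality, except with probability $O(\delta)$ over the star and the $Y_j$, property~\eqref{eq:spread} fails with probability at most $\beta2^{-(C+2)f}$ over the $X_j$. Fix such a star and such $Y_j$.

For a pair $(j,\iota)$, condition on the positions of its cross sum and compare the law of $AB$ with the law of $s_{j,\iota}$ under the random $X_j$. Their distance has expectation at most $\zeta$. Call the probes \emph{typical} if all $dK$ distances are at most $\beta$. They are atypical with probability at most $dK\zeta/\beta=2^{-Cf}/3$.

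Fix $v$ and $\tilde\sigma$, for which there are at most $2^f$ choices. Given the probes, let $p_{j,\iota}$ be the probability that $Y_j(\mathbf x,g+A^\top\psi)+\langle\psi,\tilde s_{j,\iota}\rangle$ does not depend on $\psi$. These events are independent for different pairs. Fourier expansion gives
\[
\E_g\Bigl(\E_\psi\,y(g+A^\top\psi)(-1)^{\langle\psi,\tilde s_{j,\iota}\rangle}\Bigr)^2=\sum_{B:\,AB=\tilde s_{j,\iota}}\hat y(B)^2 .
\]
The square on the left equals $1$ when the event occurs. So for typical probes,
\[
p_{j,\iota}\le\Pr[AB=\tilde s_{j,\iota}]\le\Pr_{X_j}[s_{j,\iota}=\tilde s_{j,\iota}]+\beta .
\]
Let $\bar p$ be the average of $p_{j,\iota}$ over $j\in U$ and all cells. If $\bar p\le3\beta$, then by the AM--GM inequality and~\eqref{eq:const}, the product of these probabilities is at most $(3\beta)^{\rho dK}\le2^{-(C+2)f}$.

Suppose instead that the probes are typical and $\bar p>3\beta$. Call a pair with $j\in U$ \emph{matched} if $s_{j,\iota}=\tilde s_{j,\iota}$. The expected fraction of matched pairs exceeds $2\beta$. So with probability at least $\beta$ over the $X_j$, at least $\beta\rho dK$ pairs are matched.

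On the other hand, fix tables $X_j$ that satisfy~\eqref{eq:spread}, and let the probes be random. There are at most $2^f$ possibilities for the set of matched pairs together with the values of the line sums $\sigma_{j,L}$. For each possibility, \eqref{eq:cross} prescribes all $d$ outputs of every matched pair, since $b_{j,\iota}$ cancels. The probes are independent. Hence $\beta\rho dK$ or more pairs are matched with probability at most $2^f2^{-\beta\rho d^2K/200}$. Comparing the two bounds and using~\eqref{eq:const},
\[
\Pr[\text{typical and }\bar p>3\beta]\le\beta^{-1}\bigl(2^{f-\beta\rho df/600}+\beta2^{-(C+2)f}\bigr)\le2\cdot2^{-(C+2)f}.
\]
Altogether, the test passes on $U$ with probability at most $2^{-Cf}/3+2^f\cdot3\cdot2^{-(C+2)f}\le2^{-Cf}$.
\end{proof}

\subsection{From Tables to Lists}

The variables of the PCP are $\cA=\cR\times\cQ^u$, and the alphabet is $\Sigma=\F_2^u$. Thus $|\cA|=N^{1+o(1)}$ and $|\Sigma|=N^{o(1)}$.

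A \emph{block} is a star with $w$ independent inner tests. A \emph{block label} answers all their queries, and is admissible in all but at most $w/(10K')$ of the inner tests. The number of block labels is at most $2^w2^{fw}2^{w/10}\le T_0:=2^{2fw}$.

An \emph{edge} of a block is drawn by picking a uniform $j\in[d]$, a random sequence of $u$ distinct inner tests, and in each of them a uniformly chosen query to the $j$th table. This gives a variable $(r_j,Q_1,\dots,Q_u)$, and each block label gives a value for it. For a random block, this variable is uniform in $\cA$. Picking the inner tests with replacement changes the law of the edge by at most $u^2/w=o(1)$.

Fix a list assignment $\cL$. Call a block \emph{bad} if, for some block label, the value of an edge drawn with replacement lies in its list with probability at least $2\rho$.

\begin{lemma}\label{lem:block}
In the \no, a random block is bad with probability at most $T_0^{-C/8}$.
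\end{lemma}

\begin{proof}
For each bad block, fix a block label that makes it bad. Let $U$ be the set of $j$ for which the above probability, conditioned on $j$, is at least $\rho$. Then $|U|\ge\rho d$. Fix one value of $U$, and let $\mathcal E$ be the event that the block is bad with this $U$. We may assume $\Pr[\mathcal E]>0$.

\emph{Step 1: advice predicts the label.}
Condition on $\mathcal E$. For each $j\in U$, draw $u+u^3$ of the block's queries to table $j$, uniformly with replacement. Write $Q_i$ for the queries and $B_i$ for the answers in the fixed label. The pairs $((r_j,Q_i),B_i)$ are exchangeable. Lemma~\ref{lem:cond}, with $\ell=u$ and $t=u^3$, gives \emph{advice} $Z_j$ consisting of a fixed number of pairs, fewer than $u^3$. It also gives a fixed function $p_j$, which we extend arbitrarily to arguments of probability zero. Let $Y_j(Q)$ be the likelier value of a bit with mean $p_j(Z_j,(r_j,Q))$.

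Put $\alpha=1/(10K')$. Let $\mathcal M_j$ be the event that $(B_1,\dots,B_u)$ lies in $\cL(r_j,Q_1,\dots,Q_u)$ and differs from $(Y_j(Q_1),\dots,Y_j(Q_u))$ in at least $\alpha u/2$ places. After the redrawing in Lemma~\ref{lem:cond}, any one string with that many differences has conditional probability at most $2^{-\alpha u/2}$. Hence
\[
\Pr[\mathcal M_j]\le2^{-\alpha u/2}\log^6N+u^{-1/2}=o(1).
\]
Suppose the block and the advice are such that $Y_j$ disagrees with the label on more than an $\alpha$ fraction of the queries to table $j$. Then $\mathcal M_j$ has conditional probability at least $\rho-o(1)$, by the Chernoff bound. So this happens with probability $o(1)$.

Thus, with probability $1-o(1)$, the tables $Y_j$ with $j\in U$ disagree with the label on at most $\alpha K'w=w/10$ queries in total. In that case at least $0.8w$ inner tests pass on $U$. Also, since $(du^3)^2/w=o(1)$, all advice queries come from distinct inner tests with probability $1-o(1)$.

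\emph{Step 2: guessing the advice.}
Now draw a block without conditioning. Choose the advice queries as before, but subject to their coming from distinct inner tests. Guess their answers uniformly, and define $Y_j$ by the same functions $p_j$. Set $Y_j=0$ for $j\notin U$. By Step~1, at least $0.8w$ inner tests pass on $U$ with probability at least $\frac12\,2^{-du^3}\Pr[\mathcal E]$.

In this experiment the advice queries are independent and uniform given the star, so the tables $Y_j$ are oblivious. Given the star, they are also independent of the inner tests that supply no advice, and at least $w/2$ of those tests must pass. By Lemma~\ref{lem:inner}, this has probability at most $O(\delta)+2^w2^{-Cfw/2}$. Summing over $U$, a block is bad with probability at most
\[
2^{d+1+du^3}\bigl(O(2^{-w^2})+2^{w-Cfw/2}\bigr)\le2^{-Cfw/4}=T_0^{-C/8}.\qedhere
\]
\end{proof}

\subsection{Amplification (Proof of Theorem~\ref{thm:pcp})}

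To draw a test, take $s=\lfloor\gamma\log N/\log T_0\rfloor$ independent blocks. Then draw $D$ independent edges, each from a uniformly chosen one of these blocks. Every $s$-tuple of block labels gives a label in $\Sigma^D$. We repeat labels so that there are exactly $T=T_0^s\le N^\gamma$. The size and uniformity properties have already been checked, and all steps take polynomial time.

\paragraph{Completeness:} Assign to $(r,Q_1,\dots,Q_u)$ the answers of the honest table of $r$. With probability at least $1-d\delta$, each surface of a star has at most a $2\eta_0$ fraction of violated equations. Each inner test is then inadmissible independently, with probability at most $2\eta_0d^2K=1/(20K')$. So the honest answers form a block label except with probability $2^{-\Omega(w)}$. This holds for all $s$ blocks with probability $1-o(1)$.

\paragraph{Soundness:} By Lemma~\ref{lem:block}, at least $\rho s$ blocks are bad with probability at most $2^sT_0^{-C\rho s/8}\le N^{-5+o(1)}$. Otherwise, for each tuple of block labels, the value of a random edge is in its list with probability at most $\rho+2\rho+o(1)\le4\rho$. By Hoeffding's inequality, some label has more than $5\rho D=\eta D$ entries in the lists with probability at most $Te^{-2\rho^2D}=N^{-\omega(1)}$. The total is at most $N^{-3}$. \qed

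\section{Hardness of $k$-Hypergraph Pricing Problems}\label{sec:pricing}

Both main theorems follow from the reduction below. Of the notation in Section~\ref{sec:pcp}, we keep only that of Theorem~\ref{thm:pcp}.

\begin{theorem}\label{thm:reduction}
Fix $\epsilon\in(0,1)$ and one of the two buying rules. Given a 3SAT formula of size $N$ and an integer $2\le k\le N$, a randomized algorithm outputs a $k$-hypergraph pricing instance and a number $Z$. The instance has at most $kN^{1+\epsilon}$ items. The running time and the number of consumers are at most $2^{kN^\epsilon}$. With probability $1-o(1)$:
\begin{itemize}
\item (\yes) $\opt\ge Z$.
\item (\no) $\opt<Z/((1-\epsilon)R_k)$.
\end{itemize}
\end{theorem}

\subsection{The Reduction}

Apply Theorem~\ref{thm:pcp} with $\gamma=\epsilon/5$ and $\eta=\epsilon/20$. Put
\[
g=\lceil N^\gamma\rceil,\qquad W_0=kg,\qquad W_1=kg^2,\qquad H=kg^3,\qquad\Lambda=N^4,\qquad\pi=\eta/D .
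\]

\paragraph{Phase 1: Items}
There are $H$ layers of $Ng$ items each, so $n=kNg^4\le kN^{1+\epsilon}\le N^3$. Each item $v$ receives an independent test, with variables $a_{v,1},\dots,a_{v,D}$. We call $(v,i)$ a \emph{port} of $v$ \emph{at} the variable $a_{v,i}$. Each port \emph{forbids} each value in $\Sigma$ independently with probability $\pi$. The expected number of ports of one layer at one variable is $M=NgD/|\cA|\ge N^{\gamma-o(1)}$.

\begin{lemma}\label{lem:ports}
With probability $1-o(1)$, the following holds.
\begin{enumerate}
\item[(a)] For every layer, variable $a$ and value $b$, the layer has at most $(1+\eta)M$ ports at $a$. Between $1$ and $(1+\eta)\pi M$ of them forbid $b$.
\item[(b)] For every set $P$ of at least $\log^4N$ ports, all but at most $\log^4N$ values are forbidden by at least $(1-\eta)\pi|P|$ ports of $P$.
\item[(c)] In the \no, every list assignment fools the tests of at most $2|\cA||\Sigma|$ items.
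\end{enumerate}
\end{lemma}

\begin{proof}
The counts in (a) have means $M$ and $\pi M$, both at least $N^{\gamma-o(1)}$. The items are independent and each contributes at most $D$, so the Chernoff bound applies.

For (b), let $\ell=\lceil\log^4N\rceil$. Given $x\ge\ell$ ports and $\ell$ values, all these values fall short with probability at most $\exp(-\eta^2\pi x\ell/2)=2^{-\Omega(x\log^2N)}$. There are at most $(nD)^x|\Sigma|^\ell=2^{O(x\log N)}$ such choices. Sum over $x$.

For (c), let $x=2|\cA||\Sigma|$. One list assignment fools $x$ or more items with probability at most $\binom nxN^{-3x}\le1/x!$. There are at most $2^{x/2}$ list assignments.
\end{proof}

We assume (a)--(c) from now on.

\paragraph{Phase 2: Consumers}
We first allow fractional consumers. For each item $v$ in a layer $h\le H-W_1$ and each $B\in[T]$, there is a \emph{class} $(v,B)$ of consumers. Its \emph{level} is $\lambda=(h-1)T+B$. Its consumers have budget $\Lambda^\lambda$ in \SMP{} and $\Lambda^{-\lambda}$ in \UDP. Their total mass is chosen so that their budgets add up to $1$.

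Let $(b_1,\dots,b_D)$ be the $B$th label of $v$. The bundles of the class are distributed as follows.
\begin{enumerate}
\item Pick $W\in\{W_0,\dots,W_1\}$ with probability $1/(Wz)$, where $z=\sum_{W=W_0}^{W_1}1/W\ge\ln g$.
\item Repeat $k-1$ times independently: pick $i\in[D]$ uniformly, and then a uniform port among those in layers $h+1,\dots,h+W$ that are at $a_{v,i}$ and forbid $b_i$. The item of this port is a \emph{blocker}.
\item The bundle consists of $v$ and the blockers.
\end{enumerate}

\paragraph{Phase 3: Finishing}
There are at most $n^kT$ pairs of a class and a bundle. Multiply all masses by $\Omega=n^kT\Lambda^{HT}$ and round down to integers. For every pricing, the rounding loses at most $\Omega$ in revenue, which is $1$ before scaling. It therefore suffices to analyze the fractional instance. The number of consumers and the running time are $2^{O(HT\log N)}\le2^{kN^\epsilon}$.

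\subsection{Analysis}

\paragraph{Completeness:}
Take the assignment of Theorem~\ref{thm:pcp}. Call an item \emph{active} if the true values of its variables form one of its labels, say the $B$th, and none of its ports forbids the true value of its variable. Items are active independently, each with probability at least $1-\eta-o(1)$.

Price each active item $v$ in a layer $h\le H-W_1$ at the budget of its class $(v,B)$. Price all other items at $0$ in \SMP{} and at $1$ in \UDP. Every blocker of this class forbids a true value, so it is inactive. Hence the class pays its whole budget. With probability $1-o(1)$, the revenue is at least $(1-2\eta)n$.

\paragraph{Soundness:}
Fix any prices $p$. In \SMP, the \emph{level} of an item $v$ is the least integer $\lambda\ge0$ with $p(v)\le\Lambda^\lambda$. In \UDP, it is the largest $\lambda\in[HT]$ with $p(v)\le\Lambda^{-\lambda}$, or $0$ if there is none. Under both rules, a consumer pays at most a $k/\Lambda$ fraction of her budget unless the highest level in her bundle equals her own level. These small payments add up to at most $nTk/\Lambda=o(n/k)$.

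Every remaining consumer, say of class $(v,B)$ and level $\lambda$, is of one of two types.
\begin{itemize}
\item Type I: the highest level among her blockers is exactly $\lambda$.
\item Type II: $v$ has level $\lambda$, and all her blockers have lower levels.
\end{itemize}
We bound the total budget of each type.

\begin{claim}\label{clm:one}
The consumers of Type I have total budget $o(n/k)$.
\end{claim}

\begin{proof}
Fix a variable $a$, a value $b$ and a layer $h'$. For a level $\lambda$ belonging to a layer $h<h'$, consider the ports in layers $h+1,\dots,h'$ that are at $a$ and forbid $b$. Rank them by decreasing level of their items. Let $y_\lambda$ of them have level at least $\lambda$, and $y'_\lambda$ have level above $\lambda$.

In any positive number of independent uniform draws from these ports, the probability that the best rank drawn is $t$ is nonincreasing in $t$. It is therefore at most $1/t$. So the highest level drawn equals $\lambda$ with probability at most
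\[
\chi(a,b,h',\lambda)=\sum_{y'_\lambda<t\le y_\lambda}\frac1t .
\]
As $\lambda$ grows, the set of ports shrinks, so $y_{\lambda+1}\le y'_\lambda$. The ranges of summation are thus disjoint, and $\sum_\lambda\chi(a,b,h',\lambda)\le1+\ln(nD)$.

For a consumer of Type I, there is an index $i$ such that the blockers drawn with index $i$ have highest level exactly $\lambda$. Given $W$ and the indices drawn, this has probability at most $\chi(a_{v,i},b_i,h+W,\lambda)$. Sum over classes, indices and $W$. A given tuple $(a,b,h',\lambda)$ determines $h$, $B$ and $W$. It arises from at most $2M$ ports $(v,i)$, and its value of $W$ has probability at most $1/W_0$. The total budget is at most
\[
|\cA||\Sigma|H\cdot\frac{2M}{W_0}\,(1+\ln(nD))=\frac{2nD|\Sigma|(1+\ln(nD))}{kg}=o(n/k).\qedhere
\]
\end{proof}

For Type II we must show that the seller gains nothing by varying the density of offered items between layers. This is the reason for the distribution of $W$.

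\begin{lemma}[Window Lemma]\label{lem:window}
Let $0<\theta\le1$ and $\psi(y)=(1-\theta y)^{k-1}$. Let $\sigma:\mathbb Z_H\to[0,1]$, and let $y(h,W)$ be the average of $\sigma(h),\dots,\sigma(h+W)$. For uniform $h\in\mathbb Z_H$ and $W$ drawn as in Phase~2,
\[
\E_{h,W}\bigl[\sigma(h)\,\psi(y(h,W))\bigr]\le\frac1{\theta R_k}+\frac1{\theta kz}.
\]
\end{lemma}

\begin{proof}
The function $\Psi(y)=\int_0^y\psi$ is concave on $[0,1]$ and takes values in $[0,1/(\theta k)]$. Write $y=y(h,W)$ and $x=y(h+1,W-1)$. Then $\sigma(h)=y+W(y-x)$. Concavity gives $\psi(y)(y-x)\le\Psi(y)-\Psi(x)$. Also $y\psi(y)\le1/(\theta R_k)$. Hence
\[
\sigma(h)\psi(y)\le\frac1{\theta R_k}+W\bigl(\Psi(y)-\Psi(x)\bigr).
\]
Put $A_W=\E_h\Psi(y(h,W))$. The average of the last term over $h$ is $W(A_W-A_{W-1})$. Its average over $W$ telescopes to $(A_{W_1}-A_{W_0-1})/z\le1/(\theta kz)$.
\end{proof}

\begin{claim}\label{clm:two}
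In the \no, the consumers of Type II have total budget at most
\[
(1+o(1))\,\frac{1+\eta}{(1-\eta)^5}\cdot\frac n{R_k}.
\]
\end{claim}

\begin{proof}
Let $S$ be the set of items whose level belongs to their own layer $h$, that is, lies in $\{(h-1)T+1,\dots,hT\}$. Only items of $S$ have consumers of Type II, and each has them in at most one class. Blockers come from later layers, so a consumer of Type II has no blocker in $S$.

Call the ports of items in $S$ the \emph{$S$-ports}. Let $\sigma_a(h)\in[0,1]$ be the number of $S$-ports at $a$ in layer $h$, divided by $(1+\eta)M$. Define $y_a(h,W)$ from $\sigma_a$ as in Lemma~\ref{lem:window}, and take $\theta=(1-\eta)^4$.

\emph{Step 1: the lists.}
Split the layers into groups of $W_0$ consecutive layers. Fix a group, with last layer $h^*$, and a variable $a$. For $h$ in the group, the window $(h,h+W]$ is the union of $(h,h^*]$ and $(h^*,h+W]$. The sets of $S$-ports at $a$ in intervals of the first kind form a chain under inclusion. So do those in intervals of the second kind.

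From each chain, select the smallest member with at least $\log^4N$ ports. Then repeatedly select the smallest member that is larger than the last selected one by a factor of more than $1/(1-\eta)$. This selects $O(\log N)$ sets. Every member with at least $\log^4N$ ports contains a selected set with at least a $1-\eta$ fraction of its ports.

Let $\cL(a)$ consist of the exceptional values, in the sense of Lemma~\ref{lem:ports}(b), of all selected sets. Then $|\cL(a)|=O(\log^5N)$, so $\cL$ is a list assignment. Discard the items of the group whose tests it fools. By Lemma~\ref{lem:ports}(c), at most $2|\cA||\Sigma|H/W_0=o(n/k)$ items are discarded over all groups. Each accounts for a budget of at most $1$.

\emph{Step 2: values outside the lists are blocked.}
Let $h\le H-W_1$ be in the group and let $b\notin\cL(a)$. Let $P$ be the set of $S$-ports at $a$ in the window $(h,h+W]$. At least $(1-\eta)^2\pi(|P|-2\log^4N)$ of them forbid $b$. In total, the window has at most $(1+\eta)\pi MW$ ports at $a$ that forbid $b$. Moreover, $|P|/((1+\eta)MW)$ is the average of $\sigma_a$ over the window, which is at least $y_a(h,W)-1/W$. So among the ports of the window at $a$ that forbid $b$, the fraction $\varphi$ of $S$-ports satisfies
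\[
\varphi\ge(1-\eta)^2y_a(h,W)-2/W_0 .
\]
It follows that $1-(1-\eta)\varphi\le(1+2/W_0)(1-\theta y_a(h,W))$. Since $k/W_0=o(1)$,
\begin{equation}\label{eq:block}
\bigl(1-(1-\eta)\varphi\bigr)^{k-1}\le(1+o(1))\,\psi(y_a(h,W)).
\end{equation}

\emph{Step 3: summing up.}
Let $v\in S$ be an item in a layer $h\le H-W_1$ that was not discarded. Let $(b_1,\dots,b_D)$ be the label that corresponds to its level. The set $I$ of indices with $b_i\notin\cL(a_{v,i})$ has size at least $(1-\eta)D$. Fix $W$, and let $\varphi_i$ be the fraction from Step~2 for the pair $(a_{v,i},b_i)$. Each blocker is in $S$ with probability at least $(1-\eta)\E_{i\in I}\varphi_i$. By convexity and~\eqref{eq:block}, no blocker is in $S$ with probability at most
\[
\E_{i\in I}\bigl(1-(1-\eta)\varphi_i\bigr)^{k-1}\le\frac{1+o(1)}{(1-\eta)D}\sum_{i=1}^D\psi\bigl(y_{a_{v,i}}(h,W)\bigr).
\]
Average over $W$ and sum over $v$, grouping the ports by variable and layer. The result is at most
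\[
\frac{(1+o(1))(1+\eta)M}{(1-\eta)D}\sum_{a\in\cA}\sum_{h=1}^H\E_W\bigl[\sigma_a(h)\psi(y_a(h,W))\bigr].
\]
Now apply Lemma~\ref{lem:window} to each $a$, and use $M|\cA|H/D=n$, $R_k<ek$ and $z\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduction}]
Put $Z=((1-2\eta)n-1)\Omega$. In the \yes, $\opt\ge Z$. In the \no, Claims~\ref{clm:one} and~\ref{clm:two} give
\[
\frac Z{\opt}\ge(1-o(1))\frac{(1-2\eta)(1-\eta)^5}{1+\eta}\,R_k\ge(1-8\eta-o(1))R_k>(1-\epsilon)R_k .\qedhere
\]
\end{proof}

\subsection{Main Hardness Results (Proofs of Theorems~\ref{thm:main} and~\ref{thm:quasi})}\label{sec:main}

For Theorem~\ref{thm:main}, take a formula of size $N$, and put $n=N^2$ and $k=k(n)\le N^{1-2\epsilon}$. Theorem~\ref{thm:reduction} gives an instance with at most $n$ items and size at most $2^{N^{1-\epsilon}}$. Add items that nobody wants until there are exactly $n$. A $(1-\epsilon)R_k$-approximation algorithm finds revenue at least $Z/((1-\epsilon)R_k)$ in the \yes, and this is impossible in the \no. If the algorithm ran in polynomial time, it would decide 3SAT in randomized time $2^{O(N^{1-\epsilon})}$, contrary to SH.

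For Theorem~\ref{thm:quasi}, use Theorem~\ref{thm:reduction} with a constant $\epsilon'\le\epsilon$ that is small in terms of $c$ and $\epsilon$. Put $n=\lceil N^{(1+2\epsilon')/(1-c)}\rceil$ and $k=\lceil n^c\rceil$. Then $k\le N$ because $c<1/2$, and $kN^{1+\epsilon'}\le n$, so we can again pad to $n$ items. The logarithm of the instance size, and hence $\log m$, is at most $N^{c/(1-c)+4\epsilon'}$. For small $\epsilon'$, both this quantity and its power $(1-c)/c-\epsilon$ are $N^{1-\Omega(1)}$. The algorithm would again contradict SH. \qed

\section{Approximation Algorithm for $k$-Hypergraph Pricing}\label{sec:algo}

For completeness, we record the analysis of the Balcan--Blum algorithm with its exact constant.

\begin{proposition}[\cite{BB07}]
Both \UDP{} and \SMP{} on $k$-hypergraphs have polynomial-time $R_k$-approximation algorithms.
\end{proposition}

\begin{proof}
For an item $v$, let $p_v$ maximize $p$ times the number of consumers who want $v$ and have budget at least $p$. Let $r_v$ be the maximum. No pricing earns more than $r_v$ from sales of $v$, so $\opt\le\sum_vr_v$.

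Offer each item independently with probability $1/k$, at price $p_v$. Price the other items at $0$ in \SMP{} and above all budgets in \UDP. Consider a consumer who wants $v$ and can afford $p_v$. With probability at least $\frac1k(1-\frac1k)^{k-1}=1/R_k$, the item $v$ is the only offered one in her bundle, and then she pays $p_v$. These events are disjoint for different $v$, so the expected revenue from them is at least $\sum_vr_v/R_k$. The method of conditional expectations makes the algorithm deterministic.
\end{proof}

\section{Open Problems}

For $k\ge n^{1/2-o(1)}$, the threshold is still known only to be $n^{1/2\pm o(1)}$. Locating it more precisely seems to need a finer assumption than SH. Our reduction is randomized, and we do not know whether the deterministic form of SH suffices. It is also open whether SH is necessary: would a $2^{N^{1-\Omega(1)}}$-time algorithm for 3SAT give a ratio below $(1-\epsilon)R_k$ for some $k\le n^{1/2-\epsilon}$? Finally, since our reduction avoids graphs, it does not improve the trade-offs of~\cite{CLN13} for independent set and induced matching.

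\end{document}
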